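# Dantzig's rule, steepest edge and Bland's rule have superpolynomial smoothed complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spielman and Teng proved that the simplex method with the shadow-vertex rule has polynomial smoothed complexity, and asked about the pivot rules used in practice. We give a negative answer for Dantzig's rule, the steepest-edge rule and Bland's rule. We construct linear programs with $n$ constraints on which these rules take $n^{\Omega(\log n/\log\log n)}$ pivots from a fixed starting basis. The bound holds after every inverse-polynomially small perturbation of all the data, including the zero entries. The construction makes the simplex method measure the perturbation and cancel its effect.

## 1. Introduction

Consider a linear program $\max\{c^Tx: Mx\le\zeta\}$ with $n$ constraints and $x\in\mathbb R^d$. Its *variables* are the $n$ slacks $\zeta-Mx$. In *standard form* ($Ax\le b$, $x\ge0$) these are the $s_i=b_i-(Ax)_i$ and the $x_j$. A *basis* is a set of $n-d$ variables such that the constraints of the other $d$ are linearly independent.

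For a nonbasic variable $j$, the *edge* $\Delta^j\in\mathbb R^n$ is the change in all variables when $j$ rises by one and the other nonbasic variables stay at zero. The *reduced cost* $r_j$ is the corresponding change in the objective. Among the *improving* variables, those with $r_j>0$:

- **Dantzig's rule** maximizes $r_j$.
- **$\ell_p$ steepest edge** ($1\le p\le\infty$) maximizes $r_j/\|\Delta^j\|_p$.
- **Geometric steepest edge** divides $r_j$ by the Euclidean length of the change in $x$ instead.
- **Bland's rule** takes the variable of least index.

All of these rules are exponential in the worst case [1, 2, 3]. In the smoothed model [4], the rows of $(M,\zeta)$ have norm at most 1, and every entry receives independent $N(0,\sigma^2)$ noise. Spielman and Teng proved a bound polynomial in $n$, $d$ and $1/\sigma$ for the shadow-vertex rule. They posed the problem of analyzing the commonly used rules, and named steepest increase among the "good candidates for smoothed analysis" [4, §6.2].

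### Previous results

The known polynomial upper bounds concern shadow-vertex rules. The best is $O(\sigma^{-1/2}d^{11/4}\log^{7/4}n)$, by Bach and Huiberts [5].

The known lower bounds in this model are all polynomial in $n$ and $1/\sigma$:

- The classical worst-case examples survive exponentially small noise [4].
- Huiberts, Lee and Zhang [6] obtain shadows of size $\Omega(\min\{2^d,(\sigma d\sqrt{\log d})^{-1/2}\})$.
- Bach and Huiberts [5] obtain $\Omega(\sigma^{-1/2}d^{1/2}\ln(4/\sigma)^{-1/4})$ pivots for every rule, using $\lfloor(4/\sigma)^d\rfloor$ constraints.

Other lower bounds require noise that preserves the structure of the instance. Cornelissen and Manthey [7] prove a polynomial lower bound for the network simplex method with Dantzig's rule when only the costs are perturbed. Superpolynomial bounds are known when zero entries stay zero, by Christ and Yannakakis [8] and by Bach, Black, Huiberts and Kafer [9]. To my knowledge, no superpolynomial bound was known for any pivot rule when all entries are perturbed.

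### New results

**Theorem 1.** There are absolute constants $C,\kappa>0$ with the following property. For each rule above and infinitely many $n$, there are a linear program with $n$ constraints and entries of absolute value at most $n^C$, and a basis $B_0$, such that the following holds.

Change every entry of $M$, $\zeta$ and $c$ arbitrarily by at most $n^{-C}$. Then $B_0$ is feasible, and the rule started at $B_0$ makes at least
$$n^{\kappa\log n/\log\log n}$$
nondegenerate pivots, however ties are broken. Except for geometric steepest edge, the unperturbed program is in standard form with $b>0$, and $B_0$ is the slack basis.

**Corollary 2.** In the Gaussian model with $\sigma=n^{-C'}$, for an absolute constant $C'$, the same lower bound holds with probability $1-e^{-\Omega(n^2)}$. Hence none of these rules has polynomial smoothed complexity, even when the starting basis is fixed before the noise is drawn.

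### The idea

We start from the lower-bound method of Cornelissen and Manthey [7, §§3–4], which builds on Brunsch et al. [10]. A greedy algorithm consumes a list of elements in order of price, and each element forces another traversal of a shared gadget. Such gadgets can be nested. Every comparison has a margin, so the bound holds for every realization of the noise.

By itself this method gives only polynomial bounds. Each level of nesting works at a smaller scale, and the nesting stops when the scale reaches the noise.

We remove this limit as follows. At a well-conditioned basis, the noise changes each edge by a small $\varepsilon$, so a move of size $\delta$ causes an error of only about $\varepsilon\delta$. A small gadget is therefore harmed only by errors inherited from larger scales. Before an outer level runs the inner levels, it measures these errors by ratio tests and cancels them digit by digit. This costs a factor $O(\log K)$ in size and permits $K$ traversals. Crucially, the same $\varepsilon$ works at every level.

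Our clock is a deformed product in the sense of [1, 11]. Making the simplex method compute follows [12, 13]. The measurement is the successive-approximation method of analog-to-digital conversion.

## 2. The linear program

Let $K$ be a large integer. All inequalities below are claimed for sufficiently large $K$. Put
$$Z=K^3,\quad R=Z^5,\quad W=10^6R,\quad \nu=\frac1{4W},\quad L=\Big\lfloor\frac{\ln K}{2\ln\ln K}\Big\rfloor,\quad \theta_k=4\cdot0.9995^k .$$
Let $q$ be least with $\theta_q\le1/(2R)$. Then $q=\Theta(\log K)$ and $\theta_q>1/(3R)$.

We build a standard-form program in levels $\ell=1,\dots,L$. When level $\ell$ is under discussion, *lower* means of level less than $\ell$, and we omit $\ell$ from the notation.

### Rows and times

Let $m$ be the number of lower rows, and put $T=2mq+2K+1$. Level $\ell$ has the following rows:

- *gate rows* $G_1,\dots,G_T$ and *price rows* $P_1,\dots,P_T$, together called *clock rows*;
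- one *brake row* $E$;
- a *digit row* $D_{ik}$ for each lower row $i$ and each $1\le k\le q$. We call $i$ its *target*.

The level has times $0,\dots,T$. After times 0 and 1, each pair $(i,k)$, in lexicographic order, gets a *fill time* followed by a *test time*. The next $2K-1$ times alternate *run*, *reset*, …, *run*. Time $T$ is the *cleaning time*.

Each row $i$ has a tolerance $u_i$ and a coupling $w_i$:

| row type | $u_i$ | $w_i$ |
|---|---|---|
| digit | $1$ | $1/W$ |
| clock | $W$ | $1/2$ |
| brake | $ZW$ | $1/2$ |

In every case $w_i\le u_i/W$.

### Right-hand sides

Define $b^\ell$ on the rows of level at most $\ell$. For a lower row $i$, put $\beta_i=b_i^{\ell-1}/R$, and set
$$b^\ell_i=\beta_i+3u_i,\qquad b^\ell_{D_{ik}}=\frac{\beta_i+\theta_ku_i}{w_i},\qquad b^\ell_E=Z^4W,\qquad b^\ell_{G_t}=b^\ell_{P_t}=Z^5W.$$
The program has right-hand side $b=b^L$.

Every row satisfies $b_i^\ell\ge3u_i$. Non-digit rows satisfy $b_i^\ell\le RW$, and so $\beta_i\le W$. The largest digit entry $H_\ell$ of $b^\ell$ satisfies $H_\ell\le10^6H_{\ell-1}+10ZW$. Hence $H_\ell\le10^{7L}ZW\le Z^2W$. For lower rows this gives
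$$b_i^\ell\le4W\ \text{(clock)},\qquad b_i^\ell\le4ZW\ \text{(brake)},\qquad b_i^\ell\le10^6Z^2+3\ \text{(digit)}.\tag{1}$$

### Columns

Put
$$\alpha_{ik}=\frac{\theta_ku_i}{1000(\beta_i+\theta_ku_i)}\le\frac1{1000}.$$
Level $\ell$ has the following columns. We use the same symbol for a column and its variable.

| column | entry in its own row | further entry | $\pi$ |
|---|---|---|---|
| gate $g_t$ | $1$ in $G_t$ | | $1$ |
| price $p_t$ | $1$ in $P_t$ | $-2$ in $G_t$ | $1$ |
| brake $h$ | $1$ in $E$ | | $Z$ |
| filler $f_{ik}$ | $3/4$ in $D_{ik}$ | $w_i$ in row $i$ | $W$ |
| probe $v_{ik}$ | $1$ in $D_{ik}$ | $w_i$ in row $i$ | $W$ |
| keeper $z_{ik}$ | $1$ in $D_{ik}$ | $\alpha_{ik}w_i$ in row $i$ | $W$ |

Every column $j$ also has the entry $\pi_j$ in the brake row of every higher level.

Gates and prices are *clock columns*. Order the gates by listing the first gates $g_1$ of levels $L,L-1,\dots,1$, and then all other gates by increasing (level, time). The $j$th gate has cost $\rho=2-j/Z$. Its price column has cost $1-2\rho$.

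Fillers, probes and keepers are *digit columns*. The digit columns and $h$ are *scheduled*. A scheduled column has a function $\chi$ on the times of its level. Its cost is $\chi(0)$, and it has the entry $\chi(t-1)-\chi(t)$ in each row $P_t$ of its level. The schedules are:

- $h$: $-1$ at times $0$ and $T$, $-\nu$ at run times, and $100$ otherwise.
- $f_{ik}$: $4$ at its fill time, $-8$ at its test time, and $-200$ otherwise.
- $v_{ik}$: $-4$ at its test time, and $-200$ otherwise.
- $z_{ik}$: $-1/2$ before time $T$. At time $T$ the value is $-8$ if $i$ is a brake row, and $-4$ otherwise.

All other entries are zero. Entries in price rows have absolute value below 300. Digit rows and brake rows have only nonnegative entries.

If $m_\ell$ counts the rows up to level $\ell$, then $m_\ell=(5q+1)m_{\ell-1}+4K+3$. Thus $m_L\le K^{3/2+o(1)}$, and the number $n$ of variables satisfies
$$K\le n\le K^2.\tag{2}$$
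In particular, $Z$ exceeds any constant multiple of $n$, and $1.9<\rho<2$.

### Scaling and index order

Call gate slacks and digit slacks *heavy*, and all other variables *light*. Put $\mu=Z^{-40}$. Give weight $\omega=1$ to heavy slacks, $\omega=\mu$ to the other slacks, and $\omega=\mu^2$ to columns. For Dantzig's rule only, give the gates weight 1 instead.

The program of Theorem 1 is obtained by multiplying each variable by its weight. We always work in the unscaled variables. In these, Dantzig's rule maximizes $r_j/\omega_j$, and steepest edge maximizes $r_j/\|\Omega\Delta^j\|_p$, where $\Omega=\operatorname{diag}(\omega)$.

For Bland's rule, index the variables in this order:

1. all columns other than gates;
2. all brake slacks and price slacks;
3. the first gates, in gate order;
4. for $\ell=1,\dots,L$ in turn: the gate slacks of level $\ell$, its remaining gates in gate order, its digit slacks whose target is a brake row, and its other digit slacks.

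## 3. The script

A row *owns* its slack and the columns assigned to it in the table. It is *home* if its slack is its only basic variable. The clock of a level *shows $t$* if $g_1,p_1,\dots,g_t,p_t$ have replaced the slacks of their rows and the later clock rows are home. A level is:

- *fresh* if all its rows are home;
- *waiting* if its clock shows a run time, its brake row is home, and the only basic variable of each digit row is its slack or its keeper;
- *finished* if its clock shows $T$ and its other rows are home.

We will show that the simplex method executes Call($L$), defined as follows.

**Call($\ell$).** The call starts with the levels up to $\ell$ fresh and the higher levels waiting. For $t=1,\dots,T$ it first performs a *tick*: $g_t$ replaces $s_{G_t}$, and then $p_t$ replaces $s_{P_t}$. It then continues according to the type of $t$. For the current pair $(i,k)$, we write $D,f,v,z,\alpha,w$ without subscripts.

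- **Time 1.** $h$ replaces $s_E$.
- **Fill.** $f$ replaces $s_i$.
- **Test.** $v$ enters, and $f$ or $s_D$ leaves. If $f$ leaves, the test *fails*, and then $s_i$ replaces $v$. If $s_D$ leaves, the test *passes*; then $s_i$ replaces $f$, and then $z$ replaces $v$.
- **Run.** $s_E$ replaces $h$. If $\ell>1$, Call($\ell-1$) follows.
- **Reset.** $h$ replaces $s_E$. Then in every lower clock row the slack replaces the column, in any order.
- **Cleaning.** Every basic keeper of level $\ell$ is replaced by the slack of its row. Those whose target is a brake row go first. Otherwise the order is arbitrary.

The call ends with the levels up to $\ell$ finished. A basis is *scripted* if it occurs in Call($L$) for some test outcomes and some permitted orders. The *active* level is that of the innermost current call.

## 4. The perturbation

**Lemma 3.** In the unperturbed program, every scripted basis is nonsingular, and all entries of its edges have absolute value at most $Z^{29}$.

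*Proof.* In a scripted basis, at most one brake column is basic. Every row owns exactly one basic variable, with one possible exception: the current rows $i$ and $D$ may together own $\{f,s_D\}$, $\{v,s_D\}$ or $\{f,v\}$. In that case all lower columns are nonbasic.

Solve the basis system of $[A\mid I]$ for a right-hand side of maximum norm at most 1, in the following order. All bounds are on absolute values.

1. The non-exceptional digit rows, from the top level down, determine their basic columns. Columns that such a row does not own have entries at most $1/W$ in it. So these values are at most 2.
2. The exceptional rows give a $2\times2$ system whose inverse has entries at most $4W$. Its solution is at most $ZW$.
3. At levels with $h$ nonbasic, the price rows and then the gate rows determine the basic clock columns. These are at most $Z^2W$.
4. A basic $h$ is determined by its brake row, and is at most $Z^3W^2$. The clock columns of its level are then at most $Z^4W^2$.
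5. The remaining basic slacks are at most $Z^5W^3\le Z^{23}$.

So the system has a unique solution. Entries of $A$ are at most $W\le Z^6$, which gives the bound on edges. ∎

Put $\varepsilon=Z^{-30}$.

**Lemma 4.** Let $C$ be a large enough constant, and perturb the scaled program entrywise by at most $n^{-C}$. Then every scripted basis remains nonsingular. In unscaled variables, its reduced costs and edge entries change by at most $\varepsilon$. At the slack basis, $|s_i-b_i|\le1$ for all $i$.

*Proof.* Let $M=\binom{A}{-I}$ and $\zeta=\binom b0$. The scaled program has data $(\Omega MS,\Omega\zeta,S^Tc)$, where $S$ is a change of coordinates. For standard form, $S$ is the inverse of the part of $\Omega$ belonging to the columns. For geometric steepest edge, take $S=(M^T\Omega^2M)^{-1/2}$.

The norms of $\Omega^{\pm1}$ and $S^{\pm1}$ are at most $Z^{O(1)}=n^{O(1)}$. So for large $C$, the given perturbation corresponds to an entrywise perturbation of $(M,\zeta,c)$ by at most $Z^{-110}$.

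Let $J$ be the nonbasic set. The edges are the columns of $MM_J^{-1}$, and the reduced costs are $-c^TM_J^{-1}$. Since $M$ contains $-I$, Lemma 3 gives $\|M_J^{-1}\|\le Z^{30}$. Also $\|M\|,\|c\|\le Z^7$. Now apply the standard estimate
$$\|(M_J+\Gamma)^{-1}-M_J^{-1}\|\le2\|M_J^{-1}\|^2\|\Gamma\|,$$
which holds when $\|M_J^{-1}\|\|\Gamma\|\le1/2$. The last claim follows because the variables equal $\zeta-MM_J^{-1}\zeta_J$, and at the slack basis $\zeta_J=0$ before perturbation. ∎

With the second choice of $S$, the matrix $\Omega MS$ has orthonormal columns. After perturbation, geometric edge lengths therefore agree with $\|\Omega\Delta^j\|_2$ up to a factor $1\pm Z^{-10}$. This is within all margins below, so the geometric rule needs no separate treatment.

## 5. The entering variable

The *heavy norm* of an edge is the $\ell_p$ norm of its heavy coordinates. Our bounds on it hold for every $p$. A nonbasic variable is *background* if it is one of the following:

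- a gate with reduced cost in $(1.9,2)$ whose edge lowers its own gate slack at rate 1;
- a digit slack with reduced cost in $[0.35,0.65]$.

The edge of a background variable has heavy norm at least 1.

**Lemma 5.** Consider a scripted basis of the unperturbed program, with active level $\ell$. The table lists the variables that the script lets enter and their rivals. Every other nonbasic variable is background or has reduced cost at most $-\nu$.

| situation | enters | reduced cost | heavy norm | rival |
|---|---|---|---|---|
| tick, first pivot | $g_t$ | $\rho$ | $1$ | |
| tick, second pivot | $p_t$ | $1$ | $0$ | |
| brake on | $h$ | $100$ | $0$ | |
| brake off | $s_E$ | $\nu$ | $0$ | |
| fill | $f$ | $4$ | $\le5/4$ | |
| test at $\{f,s_D\}$ | $v$ | $4$ | $1/4$ | $s_i$: $r=8/w$, norm $\ge3/(4w)$ |
| test at $\{v,s_D\}$ | $s_i$ | $4/w$ | $\le3/(2w)$ | |
| test at $\{f,v\}$ | $s_i$ | $20/w$ | $\le1$ | |
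| test at $\{s_i,v\}$ | $z$ | $7/2$ | $\le1/2$ | $s_D$: $r=4$, norm $\ge1$ |
| reset | a lower clock slack | $\ge98$ | $\le2$ | |
| cleaning, brake targets | a digit slack | $8\pm0.15$ | in $[1,1.001]$ | those of the next line |
| cleaning, other targets | a digit slack | $4\pm0.15$ | in $[1,1.001]$ | |

At the first pivot of a tick, every improving gate has reduced cost equal to its cost, and $g_t$ is the first of them in gate order.

*Proof.* Let $y$ be the dual solution of the basis. A column has $r_j=c_j-\sum_ia_{ij}y_i$, a slack has $r_{s_i}=-y_i$, and a home row has $y_i=0$.

**(a) Clocks.** The brake rows above level $\ell$ are home. Consider a level at least $\ell$, or any level if the active brake row is home too.

A nonbasic gate has reduced cost $\rho$, and a basic gate gives $y_{G_t}=\rho$. A nonbasic $p_t$ therefore has reduced cost $1-2\rho<-2$ before $g_t$ enters, and 1 afterwards. A basic $p_t$ gives $y_{P_t}=1$.

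If exactly $p_1,\dots,p_t$ are basic, the cost of a scheduled column minus its price-row terms telescopes to $\chi(t)$. In particular, a nonbasic $h$ has reduced cost $\chi_h(t)$, and a basic $h$ gives $y_E=\chi_h(t)$.

**(b) The current pair.** Put $Y=wy_i$. By (a),
$$r_f=\chi_f-Y-\tfrac34y_D,\qquad r_v=\chi_v-Y-y_D,\qquad r_z=-\tfrac12-\alpha Y-y_D.$$
Solving for $Y$ and $y_D$ gives:

| time | basic pair | $Y$ | $y_D$ | improving variables of rows $i,D$ among $s_i,s_D,f,v,z$ |
|---|---|---|---|---|
| fill | $s_i,s_D$ | $0$ | $0$ | $f$ |
| fill | $f,s_D$ | $4$ | $0$ | none |
| test | $f,s_D$ | $-8$ | $0$ | $v,s_i$ |
| test | $v,s_D$ | $-4$ | $0$ | $s_i$ |
| test | $s_i,s_D$ | $0$ | $0$ | none |
| test | $f,v$ | $-20$ | $16$ | $s_i$ |
| test | $s_i,v$ | $0$ | $-4$ | $z,s_D$ |
| test | $s_i,z$ | $0$ | $-1/2$ | $s_D$ (background) |

The other nonbasic variables among these five have reduced cost below $-0.4$.

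**(c) Lower levels.** If $E$ is home, the lower levels are all fresh or all finished, and (a) applies to them.

If $y_E=-\nu$, they are fresh, and a lower column has $r_j=c_j+\nu\pi_j$. This lies in $(1.9,2)$ for a gate, and is at most $-1/4$ otherwise.

Now let $y_E=100$. Outside a reset, the only lower row that can have a nonzero dual is the current target $i$. By (b), $|y_i|\le20/w_i$. This bound is 40 for a non-digit row and $20W$ for a digit row. Lower clock columns therefore have reduced cost at most $2-100+80<-1$.

During a reset, the lower brake and digit rows are home. A basic lower gate gives $y_G=\rho-100$. A basic lower price column gives
$$y_P=1-2\rho-100+2y_G\in[-299,-101].$$
So the nonbasic lower clock slacks have reduced cost at least 98. For nonbasic lower clock columns, the same two negative expressions are their reduced costs.

In both cases a lower scheduled column has negative cost, and its reduced cost is at most
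$$-100\pi_j+40\pi_j+20\pi_j+150+10^5n<-1.$$
The positive terms bound the contributions of a lower brake row, its own row, its target and its price rows, respectively.

**(d) Other digit rows at the levels covered by (a).** We claim that $|w_iy_i|\le150$ for every row $i$. Parts (a)–(c) show this for non-digit rows and for the rows of the current pair. Any other digit row $D_{ik}$ is home, or has its keeper basic and
$$y_{D_{ik}}=\chi_z(t)-\alpha_{ik}w_iy_i.$$
Induction on the level now proves the claim. It also shows that the last term is at most $0.15$ in absolute value.

So the slack of a row with a basic keeper has reduced cost $-\chi_z(t)\pm0.15$. This makes it background before the cleaning time, and gives the last two lines of the table. A nonbasic keeper has reduced cost at most $-0.35$. Fillers and probes have reduced cost at most $-200+9+150$.

This proves all claims about reduced costs. At the first pivot of a tick, lower gates are improving only if $t=1$. The first gates of the higher levels are basic. So $g_t$ is the first improving gate in gate order.

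**(e) Heavy norms.** The only heavy coordinate moved by an improving gate is its own slack.

For the other edges in the table, changes in brake rows other than a target are absorbed by brake slacks or by $h$. Changes in price rows of the active level are absorbed by price slacks, or by price columns and their gates. All these variables are light. This gives the three zeros in the table.

In the order of the table, the fill and test edges act on rows $i$ and $D$ as follows. The edges of $s_i$ are multiplied by $w$.

| edge | change in $(s_i,s_D,f,v,z)$ |
|---|---|
| $f$ at $\{s_i,s_D\}$ | $(-w,-\frac34,1,0,0)$ |
| $v$ at $\{f,s_D\}$ | $(0,-\frac14,-1,1,0)$ |
| rival $s_i$ at $\{f,s_D\}$ | $(w,\frac34,-1,0,0)$ |
| $s_i$ at $\{v,s_D\}$ | $(w,1,0,-1,0)$ |
| $s_i$ at $\{f,v\}$ | $(w,0,-4,3,0)$ |
| $z$ at $\{s_i,v\}$ | $((1-\alpha)w,0,0,-1,1)$ |

Only the first two coordinates can be heavy, and $w\le1/2$. This gives the stated bounds.

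A reset edge moves at most one heavy variable, a lower gate slack, by at most 2. A cleaning edge raises its own slack by 1, and moves at most one other heavy variable, the slack of the target, by at most $0.001$. ∎

**Lemma 6.** At every non-final scripted basis of the perturbed program, each rule chooses an entering variable that the script allows.

*Proof.* Since $\varepsilon<\nu/2$, Lemmas 4 and 5 show that the perturbation does not change the set of improving variables.

*Steepest edge.* By Lemmas 3 and 4, the perturbed norm $\|\Omega\Delta^j\|_p$ differs from the unperturbed heavy norm by at most
$$n\varepsilon+n\mu(Z^{29}+\varepsilon)\le Z^{-10}.$$
Thus background variables have score below $2.1$.

At the first pivot of a tick, $g_t$ has score $\rho\pm Z^{-9}$. Every other gate has score at most $\rho-1/Z+Z^{-9}$, and digit slacks have score below 1. So $g_t$ is chosen.

In all other lines of the table, the scripted variables have score above $2.6$. For heavy norm 0, this uses $\nu\ge Z^{-6}$. The three comparisons with rivals are, up to $o(1)$: $16$ against at most $32/3$; at least $7$ against at most $4$; and at least $7.8$ against at most $4.15$.

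*Dantzig's rule.* Background variables have weight 1, and gate costs are $1/Z$ apart. This settles the first pivot of a tick. All other scripted variables have score above 3. The comparisons with rivals are, up to factors $1+o(1)$: $4/\mu^2$ against at most $8W/\mu$; $3.5/\mu^2$ against $4$; and at least $7.85$ against at most $4.15$.

*Bland's rule.* A scripted variable in group 1 or 2 of the index order precedes its rival and all background variables. A scripted first gate is the earliest improving variable.

In the remaining cases, all background variables lie in group 4 and have level at least $\ell$. A scripted lower slack precedes them. So does a scripted $g_t$. During cleaning, the background variables have level above $\ell$, and the digit slacks of level $\ell$ are indexed in an allowed order. ∎

## 6. The leaving variable

From now on, variables take their values in the perturbed program, while $a_{ij}$ still denotes the unperturbed entries. The *load* of row $i$ is
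$$s_i+\sum_{j\text{ owned by }i}a_{ij}x_j .$$

Put $\delta_\ell=R^{\ell-L}$. When discussing a call at level $\ell$, we measure all variables in units of $\delta_\ell$. The call is *well started* if its first basis is feasible and the slack values $s_i^0$ at that basis satisfy
$$|s_i^0-b_i^\ell|\le u_i\qquad\text{for all rows $i$ of level at most }\ell.$$
By Lemma 4, Call($L$) is well started.

The *face* of a call is the set of feasible points at which all variables of level above $\ell$ that are nonbasic at its start vanish. Put $\eta=Z^{-16}$.

**Lemma 7.** The face of a well-started call at level $\ell$ is bounded. On this face, every row of level $\ell$ has positive load, and
$$s_i+\sum_{\operatorname{level}(j)\le\ell}a_{ij}x_j=s_i^0\pm\eta\qquad\text{for all rows $i$ of level at most }\ell.\tag{3}$$

*Proof.* At the first basis of the call, the nonbasic variables that can move on the face are the columns of level at most $\ell$. Their only entries in higher rows are in brake rows, which are home. So the unperturbed edge of such a column $j$ moves no other column, and changes $s_i$ by $-a_{ij}$.

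Let $X$ be the sum of these columns at a point of the face. By Lemma 4, equation (3) holds with error $\varepsilon X$ in place of $\eta$. Its right-hand sides are then at most $Q=2Z^{11}+\varepsilon X$.

Digit and brake rows have nonnegative entries, so every scheduled column is at most $2Q$. The price rows give $p_t\le Q+600nQ$, and the gate rows give $g_t\le Q+2p_t$. Hence $X\le Z^2Q$, which implies $X\le4Z^{13}$. This proves boundedness and (3).

The right-hand sides of (3) are within $2u_i$ of $b_i^\ell$. Repeat the argument for the lower rows, using (1). Lower digit columns are at most $Z^3$, lower brake columns at most $6ZW$, and lower clock columns at most $Z^2W$. Thus $\pi_jx_j\le Z^3W$ for every lower column, and the load of $E$ is at least
$$Z^4W-2ZW-nZ^3W>0.$$

Scheduled columns of level $\ell$ are at most $2Z^4W$. So the load of $P_t$ is at least $Z^5W-2W-600nZ^4W>0$. The loads of $G_t$ and $D_{ik}$ are at least their right-hand sides in (3), which are positive. ∎

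**Lemma 8.** Suppose that the simplex method has followed the script so far, that all calls begun so far were well started, and that a scripted variable enters. Then the ratio test selects a leaving variable that the script allows. If a new call begins after this pivot, it is well started.

*Proof.* Let $\ell$ be the active level. The edge lies in the face of the current call and in the face of every enclosing call. By Lemma 7, it is bounded, and all rows of level at least $\ell$ have positive load along it. We use the following observation.

> (∗) Suppose that a row has positive load along the edge, owns exactly one basic variable, and does not own the entering variable. Then its basic variable does not leave.

It remains to control the lower rows and the current pair. For a lower row $i$, put
$$\tilde b_i=s_i+\sum_{\operatorname{level}(j)<\ell}a_{ij}x_j.$$
By (3),
$$\tilde b_i=s_i^0-w_i\sum_k(f_{ik}+v_{ik}+\alpha_{ik}z_{ik})\pm\eta,\qquad \operatorname{load}(D_{ik})=s^0_{D_{ik}}\pm\eta.\tag{4}$$

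Define the *excess* of row $i$ by $e_{i,0}=s_i^0-\beta_i\in[2u_i,4u_i]$ and
$$e_{i,k}=\begin{cases}e_{i,k-1}-\alpha_{ik}w_is^0_{D_{ik}}&\text{if test $(i,k)$ passes,}\\ e_{i,k-1}&\text{if it fails.}\end{cases}$$
As part of the induction along the script, we prove
$$0\le e_{i,k}\le1.0001\,\theta_ku_i.\tag{5}$$
This holds for $k=0$.

In statements about row $i$, write $\approx$ for equality up to $10^{-5}\theta_qu_i$. This allowance exceeds $w_i+n\eta$, because $w_i+n\eta\le2u_i/W$. It is smaller than $\beta_i$, because $\beta_i\ge3u_i/R$.

**Before the first run.** All lower columns vanish, so $s_i=\tilde b_i$. Suppose row $i$ is not being filled or tested, and has had $k$ tests. Then (4) and (5) give $s_i\approx\beta_i+e_{i,k}$, and so $s_i>0$.

For the current pair, write $\beta=\beta_i$, $u=u_i$ and $e=e_{i,k-1}$. Since $|s_D^0-b_D^\ell|\le1$, equation (4) gives
$$s_i+w(f+v+\alpha z)\approx\beta+e,\qquad w\big(s_D+\tfrac34f+v+z\big)\approx\beta+\theta_ku.\tag{6}$$
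By (∗), in a fill or test pivot only a variable of row $i$ or $D$ can leave.

During the fill and the following tick, $v=z=0$. By (5) and (6), $wf\le\beta+1.001\,\theta_ku$, and hence $s_D>0$. So $s_i$ leaves in the fill. During the following tick $s_i=0$, so $wf\approx\beta+e$ and $f>0$. Thus all ticks, and the pivot at time 1, remove the basic variable of the entering variable's own row.

In the test, $v$ enters, and $f$ or $s_D$ leaves. The script allows both.

*Suppose $f$ leaves.* At the new vertex $s_i=f=z=0$ and $s_D\ge0$. So (6) gives $e\le1.0001\,\theta_ku$, which is (5).

Next $s_i$ enters. By part (e) of the proof of Lemma 5, its unperturbed edge raises $s_D$ at rate $1/w>\varepsilon$. So $s_D$ rises in the perturbed program too, and $v$ leaves.

*Suppose $s_D$ leaves.* At the new vertex $s_i=s_D=z=0$ and $\frac34f+v\le f+v$. So (6) gives $e\ge0.9999\,\theta_ku$. The amount subtracted from the excess satisfies
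$$0.0009\,\theta_ku\le\alpha ws_D^0\le0.0011\,\theta_ku.$$
Therefore
$$0\le e_{i,k}\le\Big(\frac{1.0001}{0.9995}-0.0009\Big)\theta_ku<\theta_ku,$$
which gives (5).

Next $s_i$ enters and raises $v$ at unperturbed rate $3/w>\varepsilon$, so $f$ leaves. Then $z$ enters and raises $s_i$ at unperturbed rate $(1-\alpha)w>\varepsilon$, so $v$ leaves.

The pivots that follow the entry of $v$ are determined by signs of edge entries alone. The argument therefore covers ties and arbitrarily close ties in the test.

**From the first run until cleaning begins.** The set of basic keepers of level $\ell$ is now fixed, so $\tilde b_i\approx\beta_i+e_{i,q}$. By (5) and $\theta_q\le1/(2R)$,
$$|R\tilde b_i-b_i^{\ell-1}|\le u_i.\tag{7}$$
When Call($\ell-1$) begins, all lower columns vanish and $s_i=\tilde b_i$. Since $\delta_{\ell-1}=\delta_\ell/R$, inequality (7) says exactly that this call is well started.

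Whenever level $\ell$ is active, all lower scheduled columns vanish. So a lower digit or clock row has load at least $\tilde b_i>0$. A lower brake row $E'$ has load at least
$$\tilde b_{E'}-3n\max\{\tilde b_i: i\text{ a clock row of level below that of }E'\},\tag{8}$$
where an empty maximum is 0. This uses $p_t\le\tilde b_{P_t}$ and $g_t\le\tilde b_{G_t}+2p_t$.

The clock rows in (8) have level at most $\ell-2$. By (1) and (7), they satisfy $\tilde b_i\le5W/R$, whereas $\tilde b_{E'}\ge2ZW/R$. So (8) is positive.

All rows thus have positive load. By (∗), the leaving variable is the basic variable of the entering variable's own row, as the script requires.

**Cleaning.** Each keeper of level $\ell$ that is still basic lies between 0 and $s^0_{D_{ik}}+\eta$. By (4), each $\tilde b_i$ therefore lies between $\beta_i+e_{i,q}$ and $s_i^0$, up to the allowance in $\approx$. In particular, it is positive.

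While keepers with brake targets are being removed, the bounds just used in (8) remain valid. Afterwards $\tilde b_{E'}\approx s^0_{E'}\ge2ZW$, and lower clock rows have $\tilde b_i\le6W$. So (8) stays positive throughout, and (∗) applies again. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* By Lemma 4, the slack basis is feasible and Call($L$) is well started. By Lemmas 6 and 8 and induction on the number of pivots, each rule executes all of Call($L$).

A call above level 1 makes $K$ calls, and a call at level 1 makes more than $K$ ticks. The first pivot of every tick is nondegenerate, because the gate rises from zero to the positive load of its row. So there are at least $K^L$ nondegenerate pivots. By (2),
$$K^L\ge n^{L/2}=n^{\Omega(\log n/\log\log n)}.$$
All entries of the scaled program are at most $Z^{O(1)}=n^{O(1)}$. ∎

*Proof of Corollary 2.* Divide $M$ and $\zeta$ by $n^{C+1}$, so that all rows have norm at most 1. This changes no decision of any rule. Take $\sigma=n^{-2C-2}$. With probability at least $1-2(n+1)^2e^{-n^2/2}$, every noise entry has absolute value at most $n\sigma=n^{-2C-1}$. On this event Theorem 1 applies. Since $d<n$ and $1/\sigma=n^{O(1)}$, the expected number of pivots exceeds every polynomial in $n$, $d$ and $1/\sigma$. ∎

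**Scope.** The theorem concerns the simplex method started from a prescribed feasible basis, as the textbook method is when $b>0$. It does not cover an initialization that discards this basis. The constant $C$ is large, and I prove no matching upper bound. The greatest-improvement rule and randomized rules, which Spielman and Teng also mention, are not settled here.
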